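\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rH}{\mathrm H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
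\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\bF}{\mathbf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sh}{\mathsf h}
\newcommand{\db}{\bar\partial}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title{A multiplicity free Dolbeault resolution of the de Rham complex of the Drinfeld space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega^\bullet$ be the complex of global differential forms on the Drinfeld space of dimension $n-1$ over a finite extension $K$ of $\Q_p$. To each branch of the $p$-adic logarithm we attach an explicit $n\times n$ double complex of (duals of) multiplicity free, finite length, admissible locally analytic representations of $\GL_n(K)$. Its $j$-th row resolves $\Omega^j$, its $k$-th column resolves $H^k(\Omega^\bullet)$, and we list the irreducible constituents of all its terms. This gives an explicit splitting of $\Omega^\bullet$ in all degrees, where Breuil and Qian had explicit sections in degrees $0$, $1$ and $n-1$. The same results hold for the holomorphic discrete series.
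\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$ and a $K$-vector space $V$ of dimension $n\geq 2$, and put $G=\GL(V)$. The spaces of differential forms on the Drinfeld space of $V$ are finite length modules over the algebra $D(G)$ of locally analytic distributions on $G$. In this paper we enlarge them by means of $p$-adic logarithms until every closed form has a primitive, while keeping them of finite length and multiplicity free. We first recall what is known, and then state our results.

\subsection{Historical background}

The Drinfeld space $\bH=\bH_V$ is obtained from the rigid analytic space $\bP(V)$ of lines in $V$ by deleting all $K$-rational hyperplanes. It is quasi-Stein, so its de Rham cohomology groups $H^k$ are computed by the complex of global forms
\[\Omega^\bullet=[\Omega^0\to\Omega^1\to\cdots\to\Omega^{n-1}].\]

For $S\subseteq[1,n-1]$ let $\Fl_S$ be the compact space of $K$-rational flags in $V$ whose set of dimensions is $S$, and let
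\[v_S=C^\infty(\Fl_S)\Big/\sum_{S'\subsetneq S}C^\infty(\Fl_{S'})\]
be the smooth generalized Steinberg representation. Thus $v_\emptyset=1_n$ is the trivial representation and $v_{[1,n-1]}=\St_n$. If $\pi$ is smooth of finite length, we write $\pi^\sim$ for its contragredient and $\widehat\pi=(\pi^\sim)^\vee$ for the full dual of $\pi^\sim$. Schneider and Stuhler proved:

\begin{thm}[\cite{SS91}]\label{SS}
For $0\leq k\leq n-1$ the $D(G)$-module $H^k$ is isomorphic to the simple module $(v_{[n-k,n-1]})^\vee=\widehat v_{[1,k]}$.
\end{thm}

The modules $\Omega^j$ themselves were studied by Morita for $n=2$, by Schneider and Teitelbaum \cite{ST02b} for $j=n-1$, by Pohlkamp for $j=0$, and by Orlik \cite{Or08,Or15} in general. Their constituents are duals of the Orlik--Strauch representations $\cF_P^G(\sM,\pi)$ of \cite{OS15}. Let $P_u$ be the stabilizer of a $u$-dimensional subspace $U$, with Levi quotient $\GL(U)\times\GL(V/U)$. For $u,i\in[1,n-1]$ let $L_{u,i}$ be the simple highest weight module denoted $L(w_{u,i}\cdot0)$ in \cite[\S1.2]{BQ}. These modules are infinite dimensional and pairwise non-isomorphic, and $L_{u,i}$ lies in the category $\cO^{\fp_u}_{\rm alg}$.

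\begin{thm}[\cite{Or08}, {\cite[Thm.~1.2.1]{BQ}}]\label{BQthm}
The module $\Omega^j$ is coadmissible and multiplicity free. Its constituents are $H^j$ and the $\cF_{P_u}^G(L_{u,i},1_u\boxtimes\St_{n-u})^\vee$ with $u,i\in[1,n-1]$ and $i\in\{n-j-1,n-j\}$.
\end{thm}

Breuil and Qian moreover determine all the submodules of $\Omega^j$.

Building on work of Dat \cite{Dat06} and Orlik \cite{Or05}, Schraen \cite[Thm.~6.1]{Sch11} showed that $\Omega^\bullet$ is isomorphic to $\bigoplus_kH^k[-k]$ in the derived category of abstract $D(G)$-modules. His proof rests on the vanishing of obstruction groups and does not exhibit an isomorphism. In the same large category, Qian \cite{Qi25} has recently described a candidate for the splitting that comes from Hyodo--Kato cohomology.

Breuil and Qian asked for a splitting made of explicit modules of finite length. They constructed a section $H^{n-1}[1-n]\dashrightarrow\Omega^\bullet$ out of multiplicity free modules (\cite[Thm.~1.2.2, Cor.~1.2.3]{BQ}). They also treated the degrees $0$ and $1$, and they report a more complicated construction in degree $2$ for $n=4$. For $2\leq k\leq n-2$ they conjectured that a section at least exists in the derived category of finite length modules with Orlik--Strauch constituents (\cite[Conj.~1.2.4]{BQ}). They left open whether it could be as simple as in top degree.

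\subsection{The main results}

We fix a branch $\log:K^\times\to K$ of the $p$-adic logarithm. Our construction involves no other choice, and it treats all degrees at once.

\begin{thm}[Theorem \ref{double}]\label{mainA}
There is an explicit double complex $(\tO^{j,k},d,\db)_{0\leq j,k\leq n-1}$ of finite length coadmissible $D(G)$-modules, with morphisms of complexes $\Omega^\bullet\to\tO^{\bullet,0}$ and $(H^\bullet,0)\to\tO^{0,\bullet}$, such that all the sequences
\begin{gather*}
0\to\Omega^j\to\tO^{j,0}\xrightarrow{\db}\tO^{j,1}\xrightarrow{\db}\cdots\xrightarrow{\db}\tO^{j,n-1}\to0,\\
0\to H^k\to\tO^{0,k}\xrightarrow{d}\tO^{1,k}\xrightarrow{d}\cdots\xrightarrow{d}\tO^{n-1,k}\to0
\end{gather*}
are exact.
\end{thm}

The column $k=0$ is a global Poincar\'e lemma in finite length: it is a resolution of the constants which contains $\Omega^\bullet$.

To describe the terms, write $\nu=|\det|$, and write $\times$ for unnormalized smooth parabolic induction, with the first factor acting on the subspace. For $0\leq k\leq r\leq u\leq n$ we define a representation of $\GL_u(K)\times\GL_{n-u}(K)$ by
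\begin{equation}\label{pikru}
\pi_{k,r,u}=\Big(\nu^{n-r}(\St_k\times1_{r-k})^\sim\times\nu^{-r}1_{u-r}\Big)\boxtimes\nu^{-r}\St_{n-u}.
\end{equation}
When $u<n$ it has length $2$ if $0<k<r$, and is irreducible otherwise.

\begin{thm}[\S\ref{sec:JH}]\label{mainB}
The module $\tO^{j,k}$ is multiplicity free. Its irreducible constituents are:
\begin{enumerate}
\item the $\cF_{P_u}^G(L_{u,i},\pi)^\vee$, where $u,i\in[1,n-1]$, $i\in\{n-j-1,n-j\}$, and $\pi$ is a constituent of $\pi_{k,r,u}$ for some $r\in[k,u]$;
\item the $\widehat v_S$, where $r:=\max S-j$ is at least $k$ (with $\max\emptyset=0$) and
\[[1,k-1]\cup[r+1,r+j]\ \subseteq\ S\ \subseteq\ [1,k]\cup[r,r+j].\]
\end{enumerate}
\end{thm}

So $\tO^{j,k}$ has length $O(n^2)$, and it involves no highest weight module that is not already present in $\Omega^j$.

Let $\cC$ be the abelian category of finite length coadmissible $D(G)$-modules with trivial central and infinitesimal characters whose constituents are duals of smooth representations or of representations $\cF_{P_u}^G(L_{u,i},\pi)$. By a \emph{splitting} we mean an isomorphism $\bigoplus_kH^k[-k]\cong\Omega^\bullet$ in a derived category which is the identity on cohomology.

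\begin{cor}[\S\ref{sec:split}]\label{mainC}
\hspace{1em}
\begin{enumerate}
\item The two inclusions $\bigoplus_kH^k[-k]\to\Tot\,\tO^{\bullet,\bullet}\leftarrow\Omega^\bullet$ are quasi-isomorphisms and define a splitting in $D^b(\cC)$.
\item The splittings in the derived category of abstract $D(G)$-modules form an affine space of dimension $n(n-1)/2$. Each of them comes from an explicit splitting in $D^b(\cC)$.
\end{enumerate}
\end{cor}

Since $\cC$ is contained in the category considered by Breuil and Qian, their conjecture follows. All these statements extend to Schneider's holomorphic discrete series \cite{S92}, see \S\ref{sec:split}.

Finally, the splitting in (i) has a closed form. Let $\sA^k$ be the completed $k$-th exterior power of $H^1$.

\begin{thm}[Theorem \ref{cup}]\label{mainD}
The cup product $\sA^k\to H^k$ has an explicit continuous $G$-equivariant section $\sigma_k$. The degree $k$ part of the splitting of Corollary \ref{mainC}(i) is $\sigma_k$ followed by the $k$-th cup power of its degree $1$ part.
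\end{thm}

We do not determine the lattices of submodules of the $\tO^{j,k}$. Nor do we prove that our splitting is multiplicative, or that it is the Hyodo--Kato splitting.

\subsection{Some intermediate results and ideas of proofs}

The construction uses no computation of locally analytic Ext groups. We work with the space $\cO_V=\bigoplus_m\Gamma(\bH,\cO(m))$ of homogeneous functions on the cone over $\bH$, which is a module over the Weyl algebra of $V$.

Adjoining the logarithms of all rational linear forms gives a Koszul resolution $\cA_V^\bullet$ of $\cO_V$ whose $k$-th term contains $\sA^k$ (\S\ref{sec:log}). For $n=2$, functions with such logarithms appear in \cite{Br04}. The differential of $\cA_V^\bullet$ is a version of Besser's $p$-adic $\db$ operator \cite[\S6]{Be02}. The role of logarithmic forms in $H^\bullet$ goes back to \cite{dS01} and \cite{IS01}. The resolution $\cA_V^\bullet$ is far from coadmissible, and the problem is to cut it down.

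To a line $U\subset V$ we attach a class $\lambda_U\in H^1$, namely the regularized Haar measure on the affine space of hyperplanes complementary to $U$. A flag $U_1\subset\cdots\subset U_k$ then gives an element $\lambda_1\wedge\cdots\wedge\lambda_k$ of $\sA^k$. The key point (Proposition \ref{Lambda}) is that, when $U_k$ is fixed, these elements satisfy the relations of the Steinberg representation of $\GL(U_k)$.

We then define an exact operation $\tau*M$ which induces a smooth representation $\tau$ of $\GL(U)$ and an equivariant module $M$ on $V/U$ to an equivariant module on $V$ (\S\ref{sec:star}). It is a concrete relative of Ardakov's induction of equivariant $\mathcal D$-modules \cite{Ar}, which is compared with the Orlik--Strauch functor in \cite{AS}. By induction on $n$ we construct a finite length resolution
\[0\to\cO_V\to\Sigma_n\to\St_1*\Sigma_{n-1}\to\St_2*\Sigma_{n-2}\to\cdots\to\St_{n-1}*\Sigma_1\to0\]
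together with a morphism to $\cA_V^\bullet$. All terms after $\Sigma_n$ are induced from smaller spaces, and $\Sigma_n$ is a fibre product with $\cA^0_V$. Up to an acyclic complex of duals of smooth representations, $\tO^{\bullet,\bullet}$ is the de Rham complex of this resolution.

\subsection{Some general notation}\label{sec:not}

From now on we allow $n=1$. All our constructions are functorial for isomorphisms of vector spaces, and we index them either by the space or by its dimension. Representations are over $K$, and locally analytic means locally $K$-analytic. Gothic letters denote Lie algebras, $(-)^\vee$ is the continuous dual, and $i_Q^P$ is unnormalized smooth induction. We write $P_U$ for the stabilizer of a subspace $U\subseteq V$.

We let $\varpi$ be a uniformizer and $q$ the cardinality of the residue field, so that $|\varpi|=q^{-1}$. For a finite dimensional space $Y$ we let $|Y|$ be the dual of the line of $K$-valued Haar measures on $Y$. The group $\GL(Y)$ acts on it by $\nu$. We have $|Y^*|=|Y|^{-1}$ and $|Y|=|Y'|\otimes|Y/Y'|$. If $X$ is a Fr\'echet space and $\tau$ is smooth of finite length, then $\widehat\tau\hot X=\Hom_K(\tau^\sim,X)$.

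We use the following facts from \cite{OS15}, for products of general linear groups. Here $\sM\in\cO^\fp_{\rm alg}$, and $\pi$ is a smooth finite length representation of the Levi quotient of $P$.
\begin{itemize}
\item The module $\cF_P^G(\sM,\pi)^\vee$ is coadmissible of finite length, and finitely generated over $D(G_0)$ for $G_0$ compact open. It is exact in $\sM$ and in $\pi$.
\item If $\sM=U(\fg)\otimes_{U(\fp)}X$ with $X$ a finite dimensional algebraic representation of $P$, then $\cF_P^G(\sM,\pi)=(\mathrm{Ind}_P^GX^\vee\otimes\pi)^{\rm an}$.
\item If $Q\subseteq P$ and $\pi'$ is a representation of the Levi quotient of $Q$, then $\cF_Q^G(\sM,\pi')=\cF_P^G(\sM,i_Q^P\pi')$.
\item If $\sM$ and $\pi$ are irreducible and $P$ is maximal for $\sM$, then $\cF_P^G(\sM,\pi)$ is irreducible. For standard $P$ it then determines $P$, $\sM$ and $\pi$ (\cite[\S2]{Br16}).
\end{itemize}
A $D(G)$-module is \emph{of type OS} if it is coadmissible of finite length and its constituents are duals of such irreducible representations. Recall that linear maps between coadmissible modules are continuous and strict \cite[\S3]{ST03}.

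\section{Preliminaries on smooth representations}

We recall an exact sequence of smooth representations and construct the classes $\lambda_U$.

\subsection{Generalized Steinberg representations}

Let $U\subseteq V$ have dimension $r$, and put $\sh_U=|U|^{r-n}\otimes|V/U|^r$. Then $\sh_U^{-1}$ is the line of Haar measures on the tangent space $\Hom(U,V/U)$ of the Grassmannian. Hence integration gives
\begin{equation}\label{contra}
(\tau\times\pi)^\sim=i_{P_U}^G(\sh_U^{-1}\otimes\tau^\sim\boxtimes\pi^\sim).
\end{equation}
Evaluation at $U$ therefore turns each $x\in\sh_U\otimes\widehat\tau\hot\widehat\pi$ into a Dirac element $\langle U,x\rangle\in(\tau\times\pi)^\wedge$. As $U$ and $x$ vary, these elements span a dense subspace. For a flag $U_\bullet$ we let $\sh_{U_\bullet}$ be the product of the lines $\sh_{U_i/U_{i-1}}$, formed in $V/U_{i-1}$. It plays the same role for the flag variety.

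The $v_S$ are absolutely irreducible and pairwise non-isomorphic, and $v_S^\sim\cong v_{n-S}$. The constituents of $C^\infty(\Fl_S)$ are the $v_{S'}$ with $S'\subseteq S$, each occurring once (see \cite[\S2]{Z80}). It follows from the definitions that, for $0<r<n$, $S\subseteq[1,r-1]$ and $S'\subseteq[1,n-r-1]$, there is an exact sequence
\begin{equation}\label{two}
0\to v_{S\cup(r+S')}\to v_S\times v_{S'}\to v_{S\cup\{r\}\cup(r+S')}\to0.
\end{equation}
Let $\theta$ be the composite
\[\St_k\times1_{n-k}\hookrightarrow\St_k\times1_1\times1_{n-k-1}\twoheadrightarrow\St_{k+1}\times1_{n-k-1}.\]
The next lemma is classical. Over a finite field it is in \cite{Lu74}.

\begin{lem}\label{lusztig}
For $n\geq1$ the sequence
\[0\to1_n\xrightarrow{\theta}\St_1\times1_{n-1}\xrightarrow{\theta}\cdots\xrightarrow{\theta}\St_{n-1}\times1_1\xrightarrow{\theta}\St_n\to0\]
is exact, and $\theta(\St_k\times1_{n-k})\cong v_{[1,k]}$ for $k<n$.
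\end{lem}
\begin{proof}
By (\ref{two}) the constituents of $\St_k\times1_{n-k}$ are $v_{[1,k-1]}$ (if $k>0$) and $v_{[1,k]}$ (if $k<n$). The map $\theta$ is induced by the inclusion $C^\infty(\Fl_{[1,k]})\subseteq C^\infty(\Fl_{[1,k+1]})$, where $\Fl_{[1,n]}$ means $\Fl_{[1,n-1]}$. So its image has $v_{[1,k]}$ as a constituent, and this is the only constituent common to its source and its target.
\end{proof}

\subsection{Regularized Haar measures}

Let $\bP^*=\bP(V^*)(K)$ be the compact space of rational hyperplanes. Put
\[\sT=\sT_V=C^\infty(\bP^*)/K,\qquad \sA^k=\Hom_K(\wedge^k\sT,K).\]
Thus $\sA^1$ is the space of smooth distributions of total mass zero on $\bP^*$. Restriction of functions $\sT_V\to\sT_{V/U}$ embeds $\sA^1_{V/U}$ in $\sA^1_V$.

Assume $n\geq2$ and let $U=Ku$ be a line. The line $\sh_U=|U|^{-n}\otimes|V|$ is spanned by $|u|^{-n}\otimes d\ell$, where $d\ell$ is a Haar measure on $V^*$. For $\Phi\in C_c^\infty(V^*,\Q)$, Tate's integral $\int\Phi(\ell)|\ell(u)|^sd\ell$ converges for $s>0$ and lies in $(1-q^{-1-s})^{-1}\Q[q^{\pm s}]$. We evaluate it at $s=-n$ and extend $K$-linearly.

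The resulting distribution on $V^*$ is invariant under $K^\times$. Its restriction to $V^*\setminus\{0\}$ therefore factors through $\Phi\mapsto f$, where $f(\ell)=\int\Phi(t\ell)\,dt/|t|$, and defines a distribution on $\bP^*$. This distribution has total mass zero, as one sees by taking $\Phi=1_\Gamma-1_{\varpi\Gamma}$ for a lattice $\Gamma$. On the affine chart $\{\ell(u)=1\}$ it is a non-zero Haar measure. We have thus defined a $P_U$-equivariant map
\[\lambda_U:\sh_U\to\sA^1.\]
For a flag $U_1\subset\cdots\subset U_k$ with $\dim U_i=i$ and $k\leq n-1$, we put $\lambda_i=\lambda_{U_i/U_{i-1}}$, formed in $V/U_{i-1}$. Below we leave the choice of vectors in the lines $\sh$ implicit.

\begin{lem}\label{sym}
Assume $n\geq3$ and fix a plane $U_2$. For $f_1,f_2\in\sT$, the expression $\lambda_1(f_1)\lambda_2(f_2)$ is a smooth density in $U_1\in\bP(U_2)(K)$ with values in $\sh_{U_2}^{-1}$. Its integral is symmetric in $f_1$ and $f_2$.
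\end{lem}
\begin{proof}
The first statement holds because the construction is $P_{U_2}$-equivariant and the $f_i$ are smooth vectors. For the second we may assume that $f_i$ comes from a $\Q$-valued function $\Phi_i$. Let $\Psi_i\in C_c^\infty(U_2^*)$ be the integral of $\Phi_i$ along the fibres of $V^*\to U_2^*$.

Identify $U_2^*$ with $K^2$, and use the lattice $\cO_K^2$ to trivialize the lines $|U_1|$ and $|U_2/U_1|$. A line $U_1$ is the kernel of a primitive vector $w\in\cO_K^2$. Up to constants which do not depend on $U_1$, $f_1$ or $f_2$, the numbers $\lambda_1(f_1)$ and $\lambda_2(f_2)$ are the values at $s=-n$ of
\[\int_{K^2}\Psi_1(x)|\det(x,w)|^sdx\qquad\text{and}\qquad\int_K\Psi_2(tw)|t|^{s+1}dt.\]
Both are regular at $s=-n$ because $n\geq3$. Both are locally constant in $w$, uniformly in $s$. We must integrate their product against the $\GL_2(\cO_K)$-invariant measure $dw$. For $s>0$, polar coordinates $y=tw$ show that the result is a constant multiple of
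\[\int_{K^2}\int_{K^2}\Psi_1(x)\Psi_2(y)|\det(x,y)|^s\,dx\,dy.\]
This is symmetric in $\Psi_1$ and $\Psi_2$. The symmetry is an identity of rational functions of $q^{-s}$, so it persists at $s=-n$.
\end{proof}

Let $U\subset V$ have dimension $k\in[1,n-1]$. The representation $\St_k^\sim$ of $\GL(U)$ consists of the smooth densities on the space of complete flags $U_\bullet$ of $U$ whose integral over $U_i\in\bP(U_{i+1}/U_{i-1})(K)$ vanishes for each $i<k$. Evaluation at $U_\bullet$ defines an element $\langle U_\bullet\rangle\in\sh_U\otimes\widehat\St_k$, which depends linearly on a vector of $\sh_{U_\bullet}$. These elements span a dense subspace.

\begin{prop}\label{Lambda}
There is a unique continuous $P_U$-equivariant map $\Lambda_U:\sh_U\otimes\widehat\St_k\to\sA^k$ such that $\Lambda_U\langle U_\bullet\rangle=\lambda_1\wedge\cdots\wedge\lambda_k$ for every $U_\bullet$.
\end{prop}
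\begin{proof}
Send $f_1\wedge\cdots\wedge f_k\in\wedge^k\sT$ to the smooth $\sh_U^{-1}$-valued density $U_\bullet\mapsto\det(\lambda_i(f_j))$. Only the rows $i$ and $i+1$ depend on $U_i$. Expand the determinant along these two rows and apply Lemma \ref{sym} to $V/U_{i-1}$, whose dimension is $n-i+1\geq3$. This shows that the integral over $U_i$ is zero. We obtain an equivariant map $\wedge^k\sT\to\sh_U^{-1}\otimes\St_k^\sim$, and $\Lambda_U$ is its transpose.
\end{proof}

\section{Equivariant modules over the Weyl algebra}

We define the finite length category in which our resolution lives, and the operation $\tau*M$.

\subsection{Induction of $(\fg,P)$-modules}

Let $Q\subseteq P$ be parabolic subgroups of $G$. We call a $D(Q)$-module \emph{tame} if it is a union of finite length coadmissible submodules whose constituents are inflated from modules of type OS for the Levi quotient. For $X$ tame of finite length put
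\[I_Q^P(X)=D(P)\hot_{D(Q)}X=\big((\mathrm{Ind}_Q^PX^\vee)^{\rm an}\big)^\vee\]
(see \cite[\S5]{Ko11}), and extend $I_Q^P$ to all tame modules by taking unions. A continuous $Q$-map from $X$ to a Fr\'echet space with a separately continuous action of $D(P)$ extends uniquely to $I_Q^P(X)$.

As a space, $(\mathrm{Ind}_Q^PX^\vee)^{\rm an}$ is $C^{\rm an}(P/Q,X^\vee)$. So $I_Q^P$ is exact and transitive, and it commutes with inflation and with tensoring by finite dimensional representations of $P$. It also commutes with $\widehat\tau\hot(-)$ when $\tau$ is a smooth representation of a factor of the Levi quotient of $P$ which acts trivially on $P/Q$. Every simple module of type OS is a quotient of a module induced from some $X\otimes\pi^\vee$, with $X$ algebraic and $\pi$ smooth. Hence tameness is preserved by $I_Q^P$ and by tensoring with finite dimensional algebraic representations.

A \emph{$(\fp,Q)$-module} is a tame $D(Q)$-module $N$ with an action of $\fp$ which extends that of $\fq$ and for which $\fp\otimes N\to N$ is $D(Q)$-linear. Consider the relative standard resolution $U(\fp)\otimes_{U(\fq)}(\wedge^\bullet(\fp/\fq)\otimes N)$ of $N$. Its differential extends uniquely to a $D(P)$-linear differential on
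\[\mathrm C_\bullet(P/Q,N)=I_Q^P\big(\wedge^\bullet(\fp/\fq)\otimes N\big).\]
We denote the homology by $\rH_\bullet(P/Q,N)$, and we say that $N$ is \emph{acyclic} if $\rH_i=0$ for $i>0$.

The complex is exact in $N$, and its formation commutes with tensoring by finite dimensional algebraic representations of $P$. The module $\rH_0(P/Q,N)$ is the largest quotient of $I_Q^P(N)$ to which the map from $N$ is $\fp$-linear.

\begin{lem}\label{ind}
\hspace{1em}
\begin{enumerate}
\item For $\sM\in\cO^\fp_{\rm alg}$ and $\pi$ smooth of finite length, the $(\fg,P)$-module $\sM\otimes\pi^\vee$ is acyclic, and $\rH_0(G/P,\sM\otimes\pi^\vee)=\cF_P^G(\sM,\pi)^\vee$.
\item Let $N$ be a $(\fg,Q)$-module which is acyclic as a $(\fp,Q)$-module. Then $N'=\rH_0(P/Q,N)$ is a $(\fg,P)$-module, and $\rH_\bullet(G/P,N')=\rH_\bullet(G/Q,N)$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (i). Write $\sM$ as an increasing union of finite dimensional $P$-stable subspaces $\sM_a$ with $\fg\sM_a\subseteq\sM_{a+1}$. The augmented standard resolution of $\sM$ is the union over $a$ of the subcomplexes with terms $U(\fg)\otimes_{U(\fp)}(\wedge^i(\fg/\fp)\otimes\sM_{a-i})$, augmented by $\sM$. These subcomplexes lie in $\cO^\fp_{\rm alg}$. The homology of each has finite length, so it dies in a larger one. Apply the exact functor $\cF_P^G(-,\pi)^\vee$ and pass to the limit. This gives the exact complex $\mathrm C_\bullet(G/P,\sM\otimes\pi^\vee)\to\cF_P^G(\sM,\pi)^\vee\to0$.

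We prove (ii). The action of $\fg$ on $N'$ is the map $\fg\otimes N'=\rH_0(P/Q,\fg\otimes N)\to N'$. Following Hochschild and Serre, filter $\wedge^\bullet(\fg/\fq)$ by the number $a$ of factors outside $\fp/\fq$. The natural map $\mathrm C_\bullet(G/Q,N)\to\mathrm C_\bullet(G/P,N')$ is filtered, the target being filtered by the degree. On the $a$-th graded piece it is the image of $\mathrm C_\bullet(P/Q,N)\to N'$ under the exact functor $I_P^G(\wedge^a(\fg/\fp)\otimes-)$. So it is a quasi-isomorphism.
\end{proof}

\subsection{The category $\cP_V$}

Let $\cW_V$ be the algebra of polynomial differential operators on $V$. We grade it by giving degree $1$ to the linear forms and degree $-1$ to the derivations $\partial_v$, $v\in V$. The action of $G$ on $V$ gives a map $\fg\to\cW_V$, whose image generates the degree $0$ part of $\cW_V$.

\begin{defn}
An \emph{equivariant module} on $V$ is a graded $\cW_V$-module $M=\bigoplus_{m\in\Z}M_m$ such that:
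\begin{itemize}
\item each $M_m$ is a Fr\'echet space with a separately continuous action of $D(G)$;
\item $\cW_V$ acts $G$-equivariantly, by continuous operators;
\item $\fg\subset D(G)$ acts through $\fg\to\cW_V$, and the Euler operator acts on $M_m$ by $m$.
\end{itemize}
We let $\cP_V$ be the abelian category of those $M$ for which every $M_m$ is of type OS.
\end{defn}

An equivariant module which is an extension of two objects of $\cP_V$ lies in $\cP_V$. Indeed each of its components is finitely generated over $D(G_0)$. By the open mapping theorem it is then a Hausdorff topological quotient of a finite free module, so it is coadmissible. By Orlik's theorem \cite[Thm.~2.2]{Or15}, the module $\cO_V=\bigoplus_m\Gamma(\bH_V,\cO(m))$ lies in $\cP_V$.

For $U\subseteq V$ let $\delta_U$ be the simple $\cW_V$-module supported on $U$. In coordinates $z_i$ adapted to $U$ it is a tensor product of modules $K[z_i]$ (along $U$) and $K[z_i^{\pm1}]/K[z_i]$ (normal to $U$). Each non-zero component $(\delta_U)_m$ is a simple object of $\cO_{\rm alg}^{\fp_U}$, and it is infinite dimensional unless $U$ is $0$ or $V$. We have $(\delta_U)_0\neq0$ if and only if $U\neq0$, and $(\delta_U)_{-n}\neq0$ if and only if $U\neq V$.

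Suppose that a graded $(\fg,P)$-module $N$ carries a continuous $P$-equivariant action of $\cW_V$ which induces the action of $\fg$. Since $\rH_0$ commutes with tensoring by finite dimensional representations, $\cW_V$ then acts on $\rH_0(G/P,N)$. The two actions of $\fg$ on $\rH_0(G/P,N)$ agree on $N$, hence everywhere by equivariance. In particular, Lemma \ref{ind}(i) gives objects
\[\bF_U(\pi)=\rH_0(G/P_U,\delta_U\otimes\pi^\vee)=\bigoplus_m\cF_{P_U}^G((\delta_U)_m,\pi)^\vee\ \in\ \cP_V.\]
If $\pi$ is irreducible then $\bF_U(\pi)$ is simple. Indeed its non-zero components are simple, and consecutive ones are linked by non-zero operators in both directions.

\begin{lem}\label{devissage}
Every $M\in\cP_V$ has finite length, and its constituents are of the form $\bF_U(\pi)$. The constituents of $\cO_V$ are the $\bF_U(1_u\boxtimes\St_{n-u})$ with $u=\dim U\in[0,n]$, each occurring once.
\end{lem}
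\begin{proof}
Assume $M\neq0$. A simple submodule of some $M_m$ is a quotient of $I_Q^G(X\otimes\pi^\vee)$, for some parabolic $Q$ and some finite dimensional algebraic $X$. So there is a non-zero $(\cW_V,Q)$-linear map $\mathsf N\otimes\pi^\vee\to M$, where $\mathsf N=\cW_V\otimes_{U(\fq)}X$.

Take coordinates adapted to $Q$. The operators $z_i\partial_i$ act semisimply on the finitely generated module $\mathsf N$, with integer eigenvalues. Hence $\mathsf N$ is a quotient of a finite sum of modules $\cW_V/\sum_i\cW_V(z_i\partial_i-a_i)$ with $a_i\in\Z$. These are tensor products of one-variable modules with constituents $K[z_i]$ and $K[z_i^{\pm1}]/K[z_i]$. So $\mathsf N$ has finite length, with constituents $\delta_U$. Its submodules are stable under $\fq$, hence under $Q$, so each such $U$ is $Q$-stable.

Consider the first step of a composition series of $\mathsf N$ on which our map is non-zero. It gives a non-zero map $\delta_U\otimes\pi^\vee\to M$, hence a non-zero morphism $\bF_U(i_Q^{P_U}\pi)\to M$. So $M$ contains a simple object $\bF_U(\pi')$. We repeat the argument with the quotient. The process stops, because each step lowers the length of $M_0\oplus M_{-n}$.

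For $M=\cO_V$ we have $M_0=\Omega^0$, and $M_{-n}$ is a twist of $\Omega^{n-1}$ by an algebraic character. By Theorem \ref{BQthm} and \S\ref{sec:not}, the constituents with $U\neq0$ can be read off from $M_0$. Those with $U=0$ can be read off from the locally algebraic constituents of $M_{-n}$.
\end{proof}

\subsection{The operation $\tau*M$}\label{sec:star}

Let $U\subseteq V$, and let $\pr:V\to V/U$ be the projection. Let $\tau$ be a smooth finite length representation of $\GL(U)$ and let $M\in\cP_{V/U}$. We put $\pr^*M=K[V]\otimes_{K[V/U]}M$ and
\[N(\tau,M)=\sh_U\otimes\pr^*(\widehat\tau\hot M),\]
where $\hot$ is taken in each degree. This is a $P_U$-equivariant $\cW_V$-module. Filter $K[V]$ by the degree in the direction of $U$. Then $N(\tau,M)_m$ gets a $P_U$-stable filtration with graded pieces
\begin{equation}\label{grN}
\sh_U\otimes\mathrm{Sym}^aU^*\otimes\widehat\tau\hot M_{m-a}\qquad(a\geq0).
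\end{equation}
So it is tame, and it is a $(\fg,P_U)$-module through $\fg\to\cW_V$. We define
\[\tau*M=\rH_0(G/P_U,N(\tau,M)).\]
For $x\in\sh_U\otimes\widehat\tau$ and $f\in M$, we write $[U,x,f]$ for the image of $x\otimes f$ in $\tau*M$.

\begin{prop}\label{star}
The module $N(\tau,M)$ is acyclic. The module $\tau*M$ lies in $\cP_V$ and is exact in $\tau$ and in $M$. For $U\subseteq U'$ and $Q=P_U\cap P_{U'}$ we have
\begin{equation}\label{starF}
\tau*\bF_{U'/U}(\pi)=\bF_{U'}\big(i_Q^{P_{U'}}\rho\big),\qquad\text{where }\rho=\sh_U^{-1}\otimes\tau^\sim\boxtimes\pi.
\end{equation}
\end{prop}
\begin{proof}
The module $N(\tau,M)$ is exact in both variables. By Lemma \ref{devissage} it is therefore enough to prove acyclicity and (\ref{starF}) for $M=\bF_{U'/U}(\pi)$.

We have $\pr^*\delta_{U'/U}=\delta_{U'}$, whence a natural map
\[\mathrm C_\bullet(P_U/Q,\delta_{U'}\otimes\rho^\vee)\to N(\tau,M).\]
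It respects the filtrations by the degree in the direction of $U$. On the $a$-th graded piece it is the resolution of Lemma \ref{ind}(i) for $\GL(V/U)$, tensored with $\sh_U\otimes\mathrm{Sym}^aU^*\otimes\widehat\tau$. So it is a quasi-isomorphism. Lemma \ref{ind}(ii) gives
\[\rH_\bullet(G/P_U,N(\tau,M))=\rH_\bullet(G/Q,\delta_{U'}\otimes\rho^\vee).\]
By Lemma \ref{ind}(i) the right hand side is $\bF_{U'}(i_Q^{P_{U'}}\rho)$, placed in degree $0$.
\end{proof}

By (\ref{contra}), the case $U'=V$ reads
\begin{equation}\label{starO}
\tau*(\widehat\pi\otimes K[V/U])=(\tau\times\pi)^\wedge\otimes K[V],\qquad[U,x,y\otimes1]\mapsto\langle U,x\otimes y\rangle\otimes1.
\end{equation}

For an equivariant module $Y$ on $V$, let $Y^U$ be the common kernel of the $\partial_u$ with $u\in U$. By construction we have the following universal property.
\begin{equation}\label{UP}
\parbox{0.85\textwidth}{Morphisms $\tau*M\to Y$ correspond bijectively to continuous, graded, $P_U$-equivariant, $\cW_{V/U}$-linear maps $\sh_U\otimes\widehat\tau\hot M\to Y^U$.}
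\end{equation}
In particular a morphism is determined by its values on the elements $[U,x,f]$.

\begin{lem}\label{assoc}
For $U\subseteq U'$ and $M\in\cP_{V/U'}$ there is a natural isomorphism
\[\tau*(\tau'*M)\cong(\tau\times\tau')*M,\qquad[U,x,[U'/U,x',f]]\mapsto[U',\langle U,x\otimes x'\rangle,f].\]
\end{lem}
\begin{proof}
Put $Q=P_U\cap P_{U'}$ and $X=\sh_U\otimes\sh_{U'/U}\otimes\widehat\tau\hot\widehat{\tau'}\hot M$. We show that morphisms from either side to $Y$ correspond to continuous, graded, $Q$-equivariant, $\cW_{V/U'}$-linear maps $X\to Y^{U'}$.

For the left hand side this follows from (\ref{UP}) and the equality
\[\sh_U\otimes\widehat\tau\hot(\tau'*M)=\rH_0\big(P_U/Q,\ K[V/U]\otimes_{K[V/U']}X\big).\]

For the right hand side, let $\fp_{U'}$ act on $X$ through $\mathfrak{gl}(V/U')$. Dually, $\rH_0(P_{U'}/Q,X)$ then consists of the sections over the Grassmannian of $U'$ with zero derivative, that is, of the locally constant sections. So by (\ref{contra})
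\[\sh_{U'}\otimes(\tau\times\tau')^\wedge\hot M=\rH_0(P_{U'}/Q,X).\]
As $\fp_{U'}$ acts on $Y^{U'}$ through $\cW_{V/U'}$, the maps $X\to Y^{U'}$ in question are automatically $\fp_{U'}$-linear. We conclude by (\ref{UP}).
\end{proof}

We use (\ref{starO}) and Lemma \ref{assoc} as identifications. Their iterates are compatible with each other, as one sees on the generators.

\subsection{De Rham complexes}

For a graded $\cW_V$-module $M$ on which the Euler operator gives the grading, put $C^j(M)=\wedge^jV^*\otimes M_{-j}$. There are two equivariant differentials on $C^\bullet(M)$: the de Rham differential $d$, and the contraction $\iota$ with the Euler vector field. They anticommute by Cartan's formula. So
\[\Omega^\bullet(M)=\ker\iota\]
is a complex for $d$, and $\Omega^\bullet(\cO_V)=\Omega^\bullet$. The kernel of $d$ on $\Omega^0(M)=M_0$ consists of the \emph{horizontal} elements, that is, those killed by every $\partial_v$.

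We call $M$ \emph{regular} if $(C^\bullet(M),\iota)$ is exact. In that case $\Omega^n(M)=0$ and there are exact sequences
\begin{equation}\label{euler}
0\to\Omega^j(M)\to C^j(M)\xrightarrow{\iota}\Omega^{j-1}(M)\to0.
\end{equation}
In a short exact sequence, if two terms are regular then so is the third. The functor $\Omega^j$ takes bounded exact complexes of regular modules to exact complexes. For $V\neq0$ the module $\cO_V$ is regular: any non-zero $\ell\in V^*$ is invertible on it, and the product with $d\ell/\ell$ is a homotopy for $\iota$.

\begin{lem}\label{dRstar}
Let $M\in\cP_{V/U}$ be regular and let $c=\dim V/U$.
\begin{enumerate}
\item The module $\tau*M$ is regular.
\item Assume that $\Omega^\bullet(M)$ is a resolution of a finite dimensional space $F$ on which $\GL(V/U)$ acts trivially. Then $\Omega^\bullet(\tau*M)$ is a resolution of $(\tau\times1_c)^\wedge\otimes F$.
\end{enumerate}
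\end{lem}
\begin{proof}
Choose a complement of $U$. Then $C^\bullet(\pr^*M)$ is a direct sum, over $w\geq0$, of tensor products whose first factor is the complex of polynomial forms on $U$ which are homogeneous of degree $w$. For $w>0$ this factor is exact, both for $d$ and for $\iota$. So $C^\bullet(M)\to C^\bullet(\pr^*M)$ is a quasi-isomorphism for both differentials.

In particular $N=N(\tau,M)$ is regular. The $(\fg,P_U)$-modules $C^j(N)$ are acyclic by Proposition \ref{star}. By (\ref{euler}) and induction on $j$, so are the $\Omega^j(N)$. Applying $\rH_0$ to (\ref{euler}) now gives (i), together with $\rH_0(G/P_U,\Omega^j(N))=\Omega^j(\tau*M)$.

We prove (ii). Let $E^\bullet=\Omega^\bullet(\pr^*M)/\Omega^\bullet(M)$. By (\ref{euler}) and the first paragraph, $H^{i-1}(E^\bullet)\cong H^{i+1}(E^\bullet)$ for all $i$. As $E^\bullet$ is bounded, it is exact. So $\Omega^\bullet(N)$ is a bounded resolution of $\sh_U\otimes\widehat\tau\otimes F$, on which $\fg$ acts trivially. This last module is acyclic by Lemma \ref{ind}(i), and its $\rH_0$ is $(\tau\times1_c)^\wedge\otimes F$. We conclude by applying $\rH_0$.
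\end{proof}

\section{Logarithms on the Drinfeld space}\label{sec:log}

We construct the large resolution $\cA_V^\bullet$, and we show that $\lambda_1\wedge\cdots\wedge\lambda_k$ defines a non-zero cohomology class.

\subsection{The complex $\cA_V^\bullet$}

Let $X\subset\bH$ be a non-empty affinoid open subspace. Two non-zero rational linear forms $\ell,\ell'$ are \emph{$X$-equivalent} if $\ell'/\ell\in K^\times\cdot(1+\cO(X)^{\circ\circ})$. Our branch then defines $\log(\ell'/\ell)\in\cO(X)$. The equivalence classes are open, since the functions $z_i/\ell$ are bounded on $X$.

A \emph{marking} of $X$ is a locally constant map $\phi:\bP^*\to V^*\setminus\{0\}$ such that $\phi(\ell)$ is $X$-equivalent to $\ell$ for every $\ell$. Markings exist because $\bP^*$ is compact. Working modulo constant functions on $\bP^*$, markings $\phi$ and $\phi'$ give elements
\[\log(\phi'/\phi)\in\sT\otimes\cO(X),\qquad\omega_\phi=d\log\phi\in\sT\otimes\Omega^1(X).\]
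They satisfy $d\omega_\phi=0$ and $\omega_{\phi'}=\omega_\phi+d\log(\phi'/\phi)$.

We regard an element of $\Hom_K(\mathrm{Sym}^a\sT\otimes\wedge^k\sT,\cO(m)(X))$ as a polynomial $k$-form in a variable $t\in\sT$, of \emph{weight} $a+k$. We write $\db$ for the exterior derivative in $t$, and $D_y$ for the derivative in the direction $y\in\sT$, extended linearly over functions on $X$.

Let $\cA^k(X)_m$ be the space of families $(F_\phi)$, indexed by the markings of $X$, where $F_\phi$ is a sum of such $k$-forms of weights at most $n-1$ and
\begin{equation}\label{glue}
F_\phi(t)=F_{\phi'}\big(t+\log(\phi'/\phi)\big).
\end{equation}
One should think of $t$ as $\log\phi$. Any one $F_\phi$ may be chosen freely, and it determines the family. We let linear forms act by multiplication, and we let $\partial_v$ act by
\begin{equation}\label{conn}
F_\phi\longmapsto\partial_vF_\phi+D_{\omega_\phi(v)}F_\phi,\qquad\text{where }\omega_\phi(v)=\phi(v)/\phi\in\sT\otimes\cO(-1)(X).
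\end{equation}
The chain rule shows that this respects (\ref{glue}). These operators commute because $\omega_\phi$ is closed. The Euler operator acts by $m$, because $\phi/\phi=1$ is zero in $\sT$.

We put $\cA_V^k=\bigoplus_m\varprojlim_X\cA^k(X)_m$. The group $G$ acts on it by transport of structure, and $\db$ is $G$-equivariant and $\cW_V$-linear. The forms with constant coefficients give horizontal elements $\sA^k\subset\cA^k_V$ for $k\leq n-1$.

\begin{prop}\label{big}
\hspace{1em}
\begin{enumerate}
\item Each $\cA_V^k$ is an equivariant module.
\item The sequence $0\to\cO_V\to\cA_V^0\xrightarrow{\db}\cA_V^1\xrightarrow{\db}\cdots$ is exact.
\item For $U\subsetneq V$ there is a continuous pullback $\pr^*:\cA_{V/U}^\bullet\to(\cA_V^\bullet)^U$. It is $P_U$-equivariant and $\cW_{V/U}$-linear, it commutes with $\db$, and it does not increase weights.
\end{enumerate}
\end{prop}
\begin{proof}
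Let $G_0$ be the stabilizer of a lattice. There is an exhaustion of $\bH$ by $G_0$-stable affinoids $X_r$ whose restriction maps have dense image \cite[\S1]{SS91}. The Banach spaces $\cO(m)(X_r)$ are locally analytic representations of $G_0$ \cite[\S2]{ST02b}.

We prove (i). Fix $r$ and a marking $\phi$ of $X_r$. Let $\sT'$ be the finite dimensional space of vectors of $\sT$ fixed by a small principal congruence subgroup, so small that $\log(g\phi/\phi)\in\sT'\otimes\cO(X_r)$ for all $g\in G_0$. Restricting $F_\phi$ to $t\in\sT'$ defines a $G_0$-equivariant Banach quotient of $\cA^k(X_r)_m$, and $\cA^k(X_r)_m$ is the projective limit of these quotients. An element $g$ close to $1$ acts on such a quotient by
\[F_\phi(t)\longmapsto(gF_\phi)\big(t+\log(g\phi/\phi)\big),\]
where $g$ acts only on the coefficients of $F_\phi$ and on the values of $\phi$. This is analytic in $g$, and its derivative is the action of $\fg$ through (\ref{conn}). By \cite[Prop.~3.2]{ST02a} the quotient is a separately continuous $D(G_0)$-module. We pass to the limit over $\sT'$ and $r$. Together with the action of $G$, this gives the action of $D(G)$.

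We prove (ii). On each $X_r$ the sequence is exact, by the Poincar\'e lemma for polynomial forms. The weight filtration on $\cA^k(X_r)_m$ is finite. Its graded pieces do not depend on the marking, and they are products of copies of $\cO(m)(X_r)$. So $R^1\varprojlim_r$ vanishes on all terms, and exactness passes to the limit.

We prove (iii). Let $\overline X\subset\bH_{V/U}$ be an affinoid containing the image of $X$. A marking $\overline\phi$ of $\overline X$ extends to a marking $\phi$ of $X$: extend it locally constantly on each $X$-equivalence class. Put $(\pr^*F)_\phi(t)=\pr^*F_{\overline\phi}(\overline t)$, where $\overline t$ is the image of $t$ in $\sT_{V/U}$. By (\ref{glue}) this does not depend on the choices. The stated properties follow from the formulas.
\end{proof}

\subsection{A non-vanishing result}

The spaces $\Omega^j(\cA_V^k)$ form a double complex. We give all double complexes the total differential $d+(-1)^j\db$.

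\begin{lem}\label{nonzero}
For $k\leq n-1$, the cocycle $\lambda_1\wedge\cdots\wedge\lambda_k\in\Omega^0(\cA_V^k)$ is not a coboundary in $\Tot\,\Omega^\bullet(\cA_V^\bullet)$.
\end{lem}
\begin{proof}
Fix an affinoid $X$ and a marking $\phi$, and restrict $t$ to a finite dimensional subspace of $\sT$ containing the values of $\omega_\phi$. Our total complex then maps to the graded commutative algebra generated over $\Omega^\bullet(X)$ by the coordinates of $t$ and of $\db t$. The total differential becomes the derivation which extends $d$, sends $t$ to $\omega_\phi+\db t$ and kills $\db t$. Hence the substitution $t\mapsto0$, $\db t\mapsto-\omega_\phi$ defines a morphism of complexes
\[\Tot\,\Omega^\bullet(\cA_V^\bullet)\to\Omega^\bullet(X).\]
It sends our cocycle to $(-1)^k\lambda_1(\omega_\phi)\wedge\cdots\wedge\lambda_k(\omega_\phi)$.

Choose a basis $(e_i)$ of $V$ with $U_i=\langle e_1,\dots,e_i\rangle$. Let $(z_i)$ be the dual basis and put $x_i=z_i/z_n$. We take
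\[X=\{|x_i|=q^{(n-i)/n}\text{ for }1\leq i\leq n-1\}.\]
Let $B_j\subset\bP^*$ be the set of forms $\sum_ia_iz_i$ for which $j$ is the smallest index with $|a_j|$ maximal. On $X$ the term $a_jz_j$ of such a form strictly dominates the others. So $X\subset\bH$, and setting $\phi=z_j$ on $B_j$ defines a marking. Thus
\[\lambda_i(\omega_\phi)=\sum_{j<n}\lambda_i(B_j)\,d\log x_j.\]

The distribution $\lambda_i$ is supported on $\{a_1=\cdots=a_{i-1}=0\}$. This set does not meet $B_j$ for $j<i$. It meets $B_i$ in the ball $\{a_i=1,\ |a_j|\leq1\text{ for }j>i\}$, on which $\lambda_i$ is a Haar measure. So the matrix $(\lambda_i(B_j))_{i,j\leq k}$ is triangular with non-zero diagonal. The coefficient of $d\log x_1\wedge\cdots\wedge d\log x_k$ in our form is therefore a non-zero constant. For an exact form on $X$, this coefficient is a Laurent series with no constant term.
\end{proof}

\section{Complexes of locally analytic representations}

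We construct the finite length resolution of $\cO_V$ and prove the results of the introduction.

\subsection{A resolution of $\cO_V$}

We construct, by induction on $n\geq1$, an object $\Sigma_n\in\cP_n$ containing $\cO_n$ and two morphisms
\[\db:\Sigma_n\to1_1*\Sigma_{n-1},\qquad\psi:\Sigma_n\to\cA_n^0,\]
with the convention $\Sigma_0=0$. For $0\leq k\leq n-1$ we put
\[\cR^k=\cR_n^k=\St_k*\Sigma_{n-k},\]
so that $\cR^0=\Sigma_n$. For $k\geq1$ and $c=n-k$, the data in dimension $c$ determine two morphisms on $\cR^k$. The first, $\db:\cR^k\to\cR^{k+1}$, is $(-1)^k$ times the composite
\begin{equation}\label{defdb}
\St_k*\Sigma_c\xrightarrow{\St_k*\db}(\St_k\times1_1)*\Sigma_{c-1}\twoheadrightarrow\St_{k+1}*\Sigma_{c-1}.
\end{equation}
The second, $\psi:\cR^k\to\cA^k_n$, is given by
\begin{equation}\label{defpsi}
\psi[U,x,f]=\Lambda_U(x)\wedge\pr^*\psi(f).
\end{equation}
It exists by (\ref{UP}), Proposition \ref{Lambda} and Proposition \ref{big}. Note that the right hand side of (\ref{defpsi}) has weight at most $k+(c-1)=n-1$.

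\begin{thm}\label{resolution}
There are data $(\Sigma_n,\db,\psi)$, with filtrations $\cO_n=\Fil_0\subset\cdots\subset\Fil_{n-1}=\Sigma_n$, which have the following properties.
\begin{enumerate}
\item We have $\gr_a\Sigma_n\cong1_a*\cO_{n-a}$. The map $\db$ sends $\Fil_a$ to $1_1*\Fil_{a-1}$. For $a\geq1$ the induced map on $\gr_a$ comes from $\theta:1_a\hookrightarrow1_1\times1_{a-1}$.
\item The sequence $0\to\cO_n\to\cR^0\xrightarrow{\db}\cdots\xrightarrow{\db}\cR^{n-1}\to0$ is exact.
\item The map $\psi:\cR^\bullet\to\cA_n^\bullet$ is a morphism of complexes which is the identity on $\cO_n$.
\end{enumerate}
\end{thm}
\begin{proof}
For $n=1$ we take $\Sigma_1=\cO_1=\cA^0_1$. Let $n\geq2$ and assume the theorem in smaller dimensions. Then $\cR^k$, $\db$ and $\psi$ are defined for $k\geq1$.

\medskip
\textbf{Step 1}: We prove that $\cR^1\to\cdots\to\cR^{n-1}$ is a complex and that $\psi$ commutes with $\db$ on it.

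The surjection $\St_k\times1_1\times1_1\to\St_{k+2}$ factors through $\St_k\times\St_2$. So $\db^2$ on $\cR^k$ factors through $\St_k*(\db^2:\cR^0_c\to\cR^2_c)$, which is zero by induction.

By (iii) in dimension $c$ we have
\[\db\psi[U,x,f]=(-1)^k\Lambda_U(x)\wedge\pr^*\psi(\db f).\]
So it suffices to compare two morphisms $\St_k*\cR_c^1\to\cA_n^{k+1}$. The first is $[U,x,f']\mapsto\Lambda_U(x)\wedge\pr^*\psi(f')$. The second is the surjection onto $\cR^{k+1}$ followed by $\psi$. Take $x=\langle U_\bullet\rangle$ with $U_k=U$, and let $f'$ be the generator attached to a line $U_{k+1}/U$ and an element $f''\in\Sigma_{c-1}$. Both morphisms send $[U,x,f']$ to $\lambda_1\wedge\cdots\wedge\lambda_{k+1}\wedge\pr^*\psi(f'')$. Hence they are equal.

\medskip
\textbf{Step 2}: We prove that this complex is a resolution of $Z=\ker(\cR^1\to\cR^2)$, and we compute $Z$.

Put $\Fil_r\cR^k=\St_k*\Fil_{r-k}\Sigma_{n-k}$. By (i) in smaller dimensions this is a filtration by subcomplexes. By Proposition \ref{star} and Lemma \ref{assoc},
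\begin{equation}\label{grR}
\gr_r\cR^k=(\St_k\times1_{r-k})*\cO_{n-r}\qquad(k\leq r\leq n-1),
\end{equation}
and the differential on $\gr_r$ is induced by $\pm\theta$. Now $*$ is exact. So by Lemma \ref{lusztig} for $\GL_r$, the only cohomology of $\gr_r\cR^{\geq1}$ is $1_r*\cO_{n-r}$, in degree $1$. Hence $\cR^{\geq1}$ is exact in degrees at least $2$, and the induced filtration on $Z$ satisfies $\gr_rZ=1_r*\cO_{n-r}$ for $1\leq r\leq n-1$.

\medskip
\textbf{Step 3}: We define
\[\Sigma_n=\{(F,z)\in\cA_n^0\oplus Z\ :\ \db F=\psi(z)\},\qquad\psi(F,z)=F,\qquad\db(F,z)=z.\]
This is an equivariant module. For $z\in Z$ the form $\psi(z)$ is $\db$-closed by Step 1. So Proposition \ref{big}(ii) gives an exact sequence
\[0\to\cO_n\to\Sigma_n\to Z\to0.\]
In particular $\Sigma_n\in\cP_n$. We let $\Fil_a\Sigma_n$ be the inverse image of $\Fil_aZ$. Then (i) and (ii) follow from Step 2, and (iii) follows from Step 1 and the definition of $\Sigma_n$.
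\end{proof}

Note that (\ref{grR}) now also holds for $k=0$. By Lemma \ref{dRstar}(i), every $\cR^k$ is therefore regular.

\subsection{The double complex}

We first construct horizontal $G$-invariant elements $\varepsilon_{n,0},\dots,\varepsilon_{n,n-1}$ of $\Sigma_n$ such that $\varepsilon_{n,0}=1\in\cO_n$ and
\begin{equation}\label{eps}
\psi(\varepsilon_{n,i})=0,\qquad\db\varepsilon_{n,i}=\mathbf 1\otimes\varepsilon_{n-1,i-1}\qquad(i\geq1).
\end{equation}
Here $\mathbf 1\in1_1\times1_{n-1}$ is the constant function and we use (\ref{starO}). By induction, (\ref{eps}) implies that these elements are linearly independent. We denote their span by $F_n$.

Suppose that this has been done in dimensions less than $n$. Let $k\geq1$ and $c=n-k$. The ring of polynomials in $c$ variables is a simple $\cW_c$-module with only scalar endomorphisms, so its tensor product with $F_c$ embeds in $\Sigma_c$. By exactness of $*$ and (\ref{starO}) we get a space of horizontal elements
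\[\cH^k=(\St_k\times1_c)^\wedge\otimes F_c\ \subseteq\ \Omega^0(\cR^k).\]
By (\ref{defdb}), and with the convention $\varepsilon_{c-1,-1}=0$, we have
\begin{equation}\label{dbH}
\db(x\otimes\varepsilon_{c,i})=(-1)^k\,\theta(x)\otimes\varepsilon_{c-1,i-1}.
\end{equation}
Since $\theta(\mathbf 1)=0$, the element $z_i=\mathbf 1\otimes\varepsilon_{n-1,i-1}$ lies in $Z$ for $1\leq i\leq n-1$. Moreover $\psi(z_i)=0$. For $i\geq2$ this follows from (\ref{defpsi}) and (\ref{eps}). For $i=1$ it holds because $\psi(z_1)$ is a $G$-invariant linear form on the non-trivial irreducible representation $\sT$. So we can put $\varepsilon_{n,i}=(0,z_i)\in\Sigma_n$. With $\cH^0=F_n$, formula (\ref{dbH}) holds for $k=0$ as well.

By (\ref{dbH}), the complex $\cH^\bullet$ is the direct sum, over $l=k+i\in[0,n-1]$, of the completions of the complexes
\[1_n\to\St_1\times1_{n-1}\to\cdots\to\St_l\times1_{n-l}.\]
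By Lemma \ref{lusztig}, the only cohomology of the $l$-th summand is $\widehat v_{[1,l]}$, in degree $l$. Put
\[\cN^k=\db\cH^{k-1}+\bigoplus_{i\geq1}(\St_k\times1_{n-k})^\wedge\otimes\varepsilon_{n-k,i}.\]
Then $\cN^\bullet$ is an exact subcomplex of $\cH^\bullet$, and $\cH^k/\cN^k=\widehat v_{[1,k]}$. We also have $\psi(\cN^\bullet)=0$. Indeed $\psi$ kills the summands with $i\geq1$ and commutes with $\db$, while $\db$ kills the summand with $i=0$.

\begin{defn}
For $0\leq k\leq n-1$ we put
\[\tO^{0,k}=\Omega^0(\cR^k)/\cN^k,\qquad\tO^{j,k}=\Omega^j(\cR^k)\quad(1\leq j\leq n-1).\]
\end{defn}

As $d$ vanishes on $\cN^\bullet$, this is a double complex of modules of type OS.

\begin{thm}\label{double}
The row $\tO^{j,\bullet}$ is a resolution of $\Omega^j$. The column $\tO^{\bullet,k}$ is a resolution of $\cH^k/\cN^k$, and the natural map $\cH^k/\cN^k\to H^k(\Tot\,\tO^{\bullet,\bullet})=H^k$ is an isomorphism.
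\end{thm}
\begin{proof}
Since $\cN^\bullet$ is exact, it is enough to prove the three statements below for the double complex $\Omega^\bullet(\cR^\bullet)$.

\medskip
\textbf{Step 1}: The row $\Omega^j(\cR^\bullet)$ resolves $\Omega^j$.

This follows from Theorem \ref{resolution}(ii), because $\cO_n$ and the $\cR^k$ are regular. In particular the total complex has cohomology $H^\bullet$.

\medskip
\textbf{Step 2}: The inclusion $\cH^\bullet\to\Tot\,\Omega^\bullet(\cR^\bullet)$ is a quasi-isomorphism.

In degree $k$ it induces a $D(G)$-linear map $\widehat v_{[1,k]}\to H^k$. Both modules are simple by Theorem \ref{SS}, so we need only show that this map is non-zero. This is clear for $k=0$. For $k\geq1$, the element $[U_k,\langle U_\bullet\rangle,\varepsilon_{n-k,0}]$ is a cocycle of $\cH^k$. By (\ref{defpsi}) its image under $\psi$ is $\lambda_1\wedge\cdots\wedge\lambda_k$. So it is not a coboundary, by Lemma \ref{nonzero}.

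\medskip
\textbf{Step 3}: The column $\Omega^\bullet(\cR^k)$ resolves $\cH^k$.

We argue by induction on $n$, the case $n=1$ being trivial. For $k\geq1$, the induction hypothesis says that $\Omega^\bullet(\Sigma_{n-k})$ resolves $F_{n-k}$, and we apply Lemma \ref{dRstar}(ii). For $k=0$, consider the quotient of the double complex by $\cH^\bullet$. Its total complex is exact by Step 2, and we have just seen that its columns $k\geq1$ are exact. So its column $k=0$ is exact too.
\end{proof}

We identify $\cH^k/\cN^k$ with $H^k$ by this isomorphism. This proves Theorem \ref{mainA}.

\subsection{The irreducible constituents}\label{sec:JH}

We compute in Grothendieck groups. Fix $j\in[0,n-1]$ and put
\[\chi(M)=\sum_{i=0}^j(-1)^{j-i}[C^i(M)].\]
This is additive in $M$, and by (\ref{euler}) it equals $[\Omega^j(M)]$ when $M$ is regular. Since $\rH_0$ commutes with tensoring by $\wedge^iV^*$, we have
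\begin{equation}\label{chiF}
\chi(\bF_U(\pi))=\cF_{P_U}^G(\chi(\delta_U),\pi)^\vee.
\end{equation}
We put $L_{u,i}=0$ unless $u,i\in[1,n-1]$.

\begin{lem}\label{chidelta}
Let $U$ have dimension $u$ and codimension $b$. Then
\[\chi(\delta_U)=[L_{u,n-j-1}]+[L_{u,n-j}]+e_b[K],\]
where $e_b=(-1)^{j-b}$ for $b\leq j$ and $e_b=0$ for $b>j$.
\end{lem}
\begin{proof}
By Lemma \ref{devissage} and (\ref{chiF}), $[\Omega^j]$ is the sum over $u\in[0,n]$ of the classes $\cF_{P_U}^G(\chi(\delta_U),1_u\boxtimes\St_b)^\vee$. We compare this with Theorem \ref{BQthm}. By \S\ref{sec:not}, the comparison gives at once the multiplicities of the infinite dimensional simple modules in $\chi(\delta_U)$.

Let $L$ be a finite dimensional simple module, with multiplicity $m_b$ in $\chi(\delta_U)$. By (\ref{two}) we have $[(1_u\times\St_b)^\vee]=[H^b]+[H^{b-1}]$, where $H^{-1}=H^n=0$. So for $0\leq b\leq n-1$, the sum $m_b+m_{b+1}$ is $1$ if $L$ is trivial and $b=j$, and is $0$ otherwise. Finally $\delta_V=K[V]$ gives $\chi(\delta_V)=(-1)^j[K]$, which determines $m_0$. The formula follows.
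\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $r\in[k,n-1]$ and $\tau=\St_k\times1_{r-k}$. By (\ref{grR}), Lemma \ref{devissage} and (\ref{starF}), the module $\gr_r\cR^k=\tau*\cO_{n-r}$ has a filtration whose graded pieces are the $\bF_U(\pi_{k,r,u})$ with $u=\dim U\in[r,n]$. We apply (\ref{chiF}) and Lemma \ref{chidelta} to these pieces.

\medskip
\textbf{Step 1}: The constituents which are not duals of smooth representations.

These are the constituents of the modules $\cF_{P_u}^G(L_{u,i},\pi_{k,r,u})^\vee$ with $u,i\in[1,n-1]$, $i\in\{n-j-1,n-j\}$ and $r\in[k,u]$, each module being counted once. This is the list (i).

The centre of $\GL_{n-u}(K)$ acts on $\pi_{k,r,u}$ by $\nu^{-r}$, so different values of $r$ give different constituents. Now fix $r$. Up to a common shift, the cuspidal supports of the two factors of the $\GL_u$-part of (\ref{pikru}) have exponents $[n-r+1,n]$ and $[1,u-r]$. These sets are disjoint, and they are not adjacent because $u<n$. By \cite[\S2]{Z80}, $\pi_{k,r,u}$ is therefore multiplicity free and has the same length as $\tau$. So there is no repetition in (i).

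\medskip
\textbf{Step 2}: The duals of smooth representations.

Put $c=n-r$ and $b=n-u$. By (\ref{contra}) we have
\[(i_{P_u}^G\pi_{k,r,u})^\vee=\big(\tau\times(1_{c-b}\times\St_b)^\sim\big)^\wedge.\]
The constituents of $(1_{c-b}\times\St_b)^\sim$ are $v_{[1,b]}$ (if $b<c$) and $v_{[1,b-1]}$ (if $b>0$). So the sum over $b$ with coefficients $e_b$ telescopes. It gives $(\tau\times v_{[1,j]})^\wedge$ if $j<c$, and $0$ otherwise. Hence the smooth part of $[\Omega^j(\cR^k)]$ is
\[\sum_{r=k}^{n-1-j}\big[(\St_k\times1_{r-k}\times v_{[1,j]})^\wedge\big].\]
By (\ref{two}), the $r$-th term is the sum of the $[\widehat v_S]$ over all $S\subseteq[1,n-1]$ with $[1,k-1]\cup[r+1,r+j]\subseteq S\subseteq[1,k]\cup[r,r+j]$.

If $j\geq1$ then $r=\max S-j$, and we get the list (ii) without repetition. Assume $j=0$. The sets $S$ with $\max S>k$ again determine $r$. The other sets give the constituents of $(\St_k\times1_{n-k})^\wedge$, each $n-k$ times, and their sum is $[\cH^k]$. Dividing by $\cN^k$ replaces $[\cH^k]$ by $[\widehat v_{[1,k]}]$. This gives (ii) for $j=0$, again without repetition.
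\end{proof}

\subsection{Application to the splitting of the de Rham complex}\label{sec:split}

\begin{proof}[Proof of Corollary \ref{mainC}]
We prove (i). The constituents of $\tO^{j,k}$ have trivial central and infinitesimal characters. A nilpotent endomorphism of a multiplicity free module is zero. So $\tO^{j,k}$ itself has these characters, and it lies in $\cC$. The two inclusions are quasi-isomorphisms by Theorem \ref{double}, and they agree on cohomology by our identification of $\cH^k/\cN^k$ with $H^k$.

We prove (ii). Any splitting is the composite of the one in (i) with a unique unipotent automorphism of $\bigoplus_kH^k[-k]$. The entries of this automorphism lie in the groups $\Ext^{l-k}_{D(G)}(H^l,H^k)$ for $k<l$. Now $l-k$ is the lowest degree in which the smooth Ext groups between the preduals of $H^k$ and $H^l$ are non-zero, and in this degree the group is a line (\cite{Or05}, \cite[Thm.~1.3]{Dat06}). In this lowest degree it coincides with the Ext group over $D(G)$ (\cite[\S4.5]{BQ}).

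By \cite[Thm.~1.3]{Dat06} the line is spanned by the Yoneda product of non-split extensions of $H^m$ by $H^{m-1}$, for $k<m\leq l$. The module $(\St_m\times1_{n-m})^\wedge$ is such an extension (\cite[Lemma 2.2.5]{BQ}). So the line is spanned by the class of the exact sequence
\[0\to H^k\to(\St_{k+1}\times1_{n-k-1})^\wedge\xrightarrow{\theta}\cdots\xrightarrow{\theta}(\St_l\times1_{n-l})^\wedge\to H^l\to0,\]
all of whose terms lie in $\cC$.
\end{proof}

Applying $\tau_{\leq k}$ to the splitting in (i) gives the section of $\tau_{\leq k}\Omega^\bullet\to H^k[-k]$ which is asked for in \cite[Conj.~1.2.4]{BQ}.

We now make Theorem \ref{mainD} precise. Drop the bound on the weight in the definition of $\cA_V^\bullet$, by taking the union over all bounds, and let $\cB^\bullet$ be the total de Rham complex of the result. It is a differential graded algebra. By the proof of Proposition \ref{big}(ii), the inclusion of algebras $\Omega^\bullet\to\cB^\bullet$ is a quasi-isomorphism. The completed exterior algebra $\bigoplus_k\sA^k$ is a subalgebra of cocycles of $\cB^\bullet$. So the inclusion $\sA^k[-k]\to\cB^\bullet$ represents the $k$-th cup power of $\sA^1[-1]\to\cB^\bullet$.

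\begin{thm}\label{cup}
For $0\leq k\leq n-1$, the morphism $\psi$ induces a continuous $G$-equivariant section $\sigma_k:H^k\to\sA^k$ of the map $\sA^k\to H^k(\cB^\bullet)=H^k$. Its image is the closed span of the elements $\lambda_1\wedge\cdots\wedge\lambda_k$, and $\sigma_1$ is an isomorphism. The degree $k$ part of the splitting of Corollary \ref{mainC}(i) is
\[H^k[-k]\xrightarrow{\sigma_k}\sA^k[-k]\longrightarrow\cB^\bullet\xleftarrow{\ \sim\ }\Omega^\bullet.\]
\end{thm}
\begin{proof}
Since $\psi(\cN^\bullet)=0$, the map $\psi$ induces a morphism $\Tot\,\tO^{\bullet,\bullet}\to\cB^\bullet$ which is the identity on $\Omega^\bullet$. The module $H^k=\cH^k/\cN^k$ is topologically spanned by the elements $[U_k,\langle U_\bullet\rangle,1]$, and $\psi$ sends these to the elements $\lambda_1\wedge\cdots\wedge\lambda_k$. So $\psi$ maps $H^k$ continuously to $\sA^k$. The image is closed, because a continuous map between duals of discrete vector spaces is a transpose. This gives all the statements except the one on $\sigma_1$. Finally $\sigma_1$ is a non-zero map between simple modules.
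\end{proof}

We end with the holomorphic discrete series. Let $\mu_0$ be a dominant weight, and let $\mathcal T$ be the translation functor of \cite{JLS} from the infinitesimal character of $0$ to that of $\mu_0$. It is exact, and it sends $\cF_P^G(L(w\cdot0),\pi)^\vee$ to $\cF_P^G(L(w\cdot\mu_0),\pi)^\vee$. By \cite[\S5.4]{BQ}, $\mathcal T(\Omega^\bullet)$ is Schneider's complex $\mathbf D_{\mu_0}^\bullet$ of holomorphic discrete series. Applying $\mathcal T$ to $\tO^{\bullet,\bullet}$ gives:

\begin{cor}
The double complex $\mathcal T(\tO^{\bullet,\bullet})$ has multiplicity free terms. Their constituents are those of Theorem \ref{mainB}, with $L_{u,i}$ replaced by $L(w_{u,i}\cdot\mu_0)$ and $\widehat v_S$ by $L(\mu_0)\otimes\widehat v_S$. Its rows resolve the terms of $\mathbf D_{\mu_0}^\bullet$, and its columns resolve the cohomology groups of $\mathbf D_{\mu_0}^\bullet$. In particular it gives an explicit splitting of $\mathbf D_{\mu_0}^\bullet$ in all degrees.
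\end{cor}

\end{document}
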